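\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cstar}{\mathrm C^\ast}
\newcommand{\mf}[1]{\mathfrak{#1}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
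\numberwithin{equation}{section}

\title{The Jiang-Su algebra is equivariantly strongly self-absorbing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Schemaitat's theorem on strongly self-absorbing limits of generalized dimension drop algebras to actions of any compact metrizable group $G$. A variant of the construction gives a faithful strongly self-absorbing action $\cZ_G$ on the Jiang-Su algebra $\cZ$, and we classify the $\cZ_G$-stable actions on $\cZ$ up to conjugacy by equivariant KK-theory. For compact Lie groups we determine all strongly self-absorbing actions in the bootstrap class up to $\KK^G$-equivalence. It follows that a conjecture of Izumi and Ohara holds for every finite group and fails for every infinite compact Lie group.
\end{abstract}

\maketitle

\section{Introduction}

The Jiang-Su algebra $\cZ$ owes its place in the classification of nuclear $\cstar$-algebras to being \emph{strongly self-absorbing}: the first factor embedding $\cZ\to\cZ\otimes\cZ$ is approximately unitarily equivalent to an isomorphism (\cite{JS}, \cite{TW}). R{\o}rdam and Winter wrote $\cZ$ as an inductive limit of a single generalized dimension drop algebra $Z_{\mf p,\mf q}$, where $\mf p$ and $\mf q$ are coprime supernatural numbers of infinite type (\cite{RW}). Schemaitat then proved directly that the limit of $Z_{\mf p,\mf q}$ along any sequence of standard endomorphisms is strongly self-absorbing and does not depend on the sequence (\cite[Theorem 5.8]{Sch}). Another direct proof of the strong self-absorption of $\cZ$ is due to Ghasemi (\cite{Gh}).

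Szab\'o carried strong self-absorption over to group actions (\cite{Sz1}, \cite{Sz2}). On Kirchberg algebras, the theorem of Gabe and Szab\'o classifies by $\KK^G$-theory the amenable, isometrically shift-absorbing actions of any second countable locally compact group (\cite{GS}). In the stably finite case, Gardella has just classified the strongly outer amenable actions of countable groups with the Haagerup property up to cocycle conjugacy (\cite{Gar}). There the model action is the Bernoulli shift on $\cZ$. Infinite compact groups are not covered. They have no continuous Bernoulli shift, and their product type actions need projections which $\cZ$ lacks. I know of no earlier faithful strongly self-absorbing action of the circle on $\cZ$.

For a compact group $G$, Izumi and Ohara proposed a list of the possible $\KK^G$-classes. Their Conjecture A in \cite{IO} amounts to saying that every strongly self-absorbing action in the equivariant bootstrap class $\cB_G$ is $\KK^G$-equivalent to a localization $\C[S^{-1}]$ at a multiplicative subset $S$ of the representation ring $R(G)$. They prove it for finite groups in which every element has prime power order, and for $U(1)$ and $SU(2)$ after tensoring with the universal UHF-algebra.

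The first aim of this paper is to prove Schemaitat's theorem for every compact metrizable group. Supernatural numbers are replaced by sets of representations, and coprimality is dropped. We show that the limit of $Z_{\mf p,\mf q}$ along any sequence of equivariant standard endomorphisms is a strongly self-absorbing action which does not depend on the sequence (Theorem \ref{th:SSA}). For each $G$ this gives faithful examples on $\cZ$. For the trivial group it recovers \cite[Theorem 5.8]{Sch}, by a proof that needs no Basic Homotopy Lemma.

We then replace the two ends of the dimension drop algebra by a free action and an action on $\cO_\infty$. The result is a canonical faithful strongly self-absorbing action $\cZ_G$ on $\cZ$, which is $\KK^G$-equivalent to $\C$. We prove that two $\cZ_G$-stable actions on $\cZ$ are conjugate if and only if they are $\KK^G$-equivalent by an equivalence preserving the class of the unit, and we find the range of this invariant (Theorem \ref{th:class}). No equivariant UCT is assumed.

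Finally, let $G$ be a compact Lie group. We show that the strongly self-absorbing actions in $\cB_G$ correspond, up to $\KK^G$-equivalence, to the specialization closed subsets of $\Spec R(G)$. Those on $\cZ$ correspond to the subsets that avoid the primes containing the augmentation ideal (Theorem \ref{th:spec}). Hence the conjecture of Izumi and Ohara holds for $G$ exactly when $G$ is finite, and otherwise it fails for an action on $\cZ$ (Corollary \ref{cor:IO}). Two matters are left open: an intrinsic criterion for $\cZ_G$-stability, and the analogue of Theorem \ref{th:spec} for compact groups that are not Lie groups.

Several ideas are borrowed. Unitarily suspended maps and the rotation trick come from \cite{Sch}, and the unitary in Proposition \ref{prop:flip} is a variant of those in \cite{JS} and \cite{Sch}. Equivariant dimension drop algebras for finite groups appear in \cite{GH}. The limit in Theorem \ref{th:range} is a generalized inductive limit in the sense of \cite{BK}. Section \ref{sec:bootstrap} follows the method of Hopkins and Neeman (\cite{Ne}, see also \cite{DS}), which has been applied to $\KK^G$ for certain finite groups in \cite{DM}, together with Segal's description of the primes of $R(G)$ (\cite{Se}).

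\section{Preliminaries}

Throughout, $G$ is a compact metrizable group. A \emph{$G$-algebra} is a separable $\cstar$-algebra with a continuous action of $G$. Until Section \ref{sec:bootstrap}, all $G$-algebras are unital and nuclear. The algebras $\cZ$, $\cO_\infty$ and the universal UHF-algebra $\cQ$ carry the trivial action. An \emph{action on $\cZ$} is a $G$-algebra whose underlying $\cstar$-algebra is isomorphic to $\cZ$, and likewise for $\cO_\infty$.

\subsection{Morphisms}
A \emph{morphism} is a unital equivariant $\ast$-homomorphism. An \emph{approximate morphism} $(\varphi_k)\colon A\to B$ is an asymptotically multiplicative sequence of equivariant u.c.p.\ maps. We write $(\varphi_k)\approx(\psi_k)$ if there are unitaries $u_k\in B^G$ with
$$\norm{u_k\varphi_k(a)u_k^*-\psi_k(a)}\to0\qquad(a\in A).$$
Morphisms are regarded as constant sequences. By a diagonal argument, it suffices to achieve $\limsup\le\e$ on a given finite set, for each $\e>0$. We often use that pointwise convergence of contractive linear maps is uniform on compact sets, such as $G$-orbits.

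The approximate intertwining arguments of \cite[Section 2.3]{R} apply verbatim with invariant unitaries. In particular, if $\psi\varphi\approx\id$ and $\varphi\psi\approx\id$, then $\varphi\approx\theta$ for an isomorphism $\theta$.

\subsection{Strongly self-absorbing actions}\label{sub:ssa}
A $G$-algebra $D\ncong\C$ is \emph{strongly self-absorbing} if $\id\otimes1\approx\theta$ for an isomorphism $\theta\colon D\to D\otimes D$. A $G$-algebra $C$ is \emph{$D$-stable} if $C\cong C\otimes D$. We use the following facts from \cite{Sz1}; for compact groups no cocycles are needed.

If the two factor embeddings $A\to A\otimes A$ are $\approx$-equivalent and $A\ncong\C$, then $A^{\otimes\infty}$ is strongly self-absorbing. If $D$ is strongly self-absorbing, then every endomorphism of $D$ is $\approx$-equivalent to $\id_D$. If moreover $C$ is $D$-stable, there are isomorphisms $\theta_k\colon C\otimes D\to C$ with $\theta_k(c\otimes1)\to c$ for all $c\in C$.

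Without group actions, any two unital $\ast$-homomorphisms from $D\in\{\cZ,\cO_\infty\}$ to a $D$-stable $\cstar$-algebra are homotopic (\cite[Theorem 2.2]{DW}).

\subsection{Generalized dimension drop algebras}
For $G$-algebras $P$ and $Q$ put
$$Z_{P,Q}\coloneqq\{f\in C([0,1],P\otimes Q): f(0)\in P\otimes1,\ f(1)\in1\otimes Q\},$$
with the pointwise action. For a map $\mu$ into $Z_{P,Q}$ we write $\mu_t\coloneqq\ev_t\circ\mu$. The central element $t\mapsto t$ is denoted by $\iota$.

Representations are unitary and finite dimensional. We write $VW$ for a tensor product, and $V\le W$ if $V$ is isomorphic to a subrepresentation of $W$. A \emph{supernatural representation} is a set $\mf p$ of classes of nonzero representations, closed under tensor products and with a member of dimension at least two. Put
$$M_{\mf p}\coloneqq\bigotimes_{V\in\mf p}\End(V)^{\otimes\infty},\qquad Z_{\mf p,\mf q}\coloneqq Z_{M_{\mf p},M_{\mf q}}.$$
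A \emph{stage} of $M_{\mf p}$ is a finite sub-tensor product $\End(V)$.

The flip unitary $S$ of $\End(V)\otimes\End(V)$ is invariant. It is joined to $1$ by a path $(S_r)_{r\in[0,1]}$ of invariant unitaries with $S_0=1$ and $S_1=S$, which we call a \emph{flip path}. So $M_{\mf p}$ is strongly self-absorbing. Applying flip paths in all tensor factors at once shows that the two factor embeddings $M_{\mf p}\to M_{\mf p}\otimes M_{\mf p}$ are homotopic through morphisms. The algebra $M_{\mf p}^G$ is AF, so its unitary group is connected.

Morphisms out of $Z_{\mf p,\mf q}$ correspond to pairs of equivariant c.p.c.\ order zero maps on $M_{\mf p}$ and $M_{\mf q}$ which have commuting ranges and whose values at $1$ add up to $1$ (\cite[Proposition 2.5]{RW}). Here $\iota$ corresponds to the value of the second map at $1$.

A positive contraction is a \emph{Lebesgue contraction} in a unital $\cstar$-algebra if its spectral distribution under every tracial state is Lebesgue measure on $[0,1]$. An endomorphism $\mu$ of $Z_{\mf p,\mf q}$ is \emph{standard} if $\mu_t(\iota)$ is a Lebesgue contraction in $(M_{\mf p}\otimes M_{\mf q})^G$ for every $t$. For trivial $G$ this is the definition in \cite{Sch}.

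\subsection{Kirchberg algebras}
We use the triangulated structure of $\KK^G$ from \cite{MN}. Equivariantly semisplit extensions give exact triangles, and inductive limits of nuclear $G$-algebras are homotopy colimits. A class in $\KK^G(A,B)$ is \emph{unital} if it maps $[1_A]\in\K_0^G(A)$ to $[1_B]$.

A \emph{Kirchberg $G$-algebra} is a unital Kirchberg algebra with an action that is isometrically shift-absorbing in the sense of \cite{GS}. This property passes to tensor products with simple $G$-algebras. We need the following results.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} Every $G$-algebra admits a morphism to a Kirchberg $G$-algebra which is a $\KK^G$-equivalence. (This is the range theorem of \cite[Section 3]{GS}, cut down by the image of the unit.)
\item\label{K2} If $O$ is a Kirchberg $G$-algebra, every unital class in $\KK^G(A,O)$ is represented by an injective morphism, which is unique up to $\approx$ (\cite[Section 5]{GS}). By intertwining, a unital equivalence between Kirchberg $G$-algebras is represented by an isomorphism.
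\item\label{K3} Without group actions, two unital embeddings of a separable nuclear $\cstar$-algebra into a simple purely infinite $\cstar$-algebra are approximately unitarily equivalent if they have the same KK-class (Kirchberg; see \cite[Theorem B and Section 9]{Gab}).
\end{enumerate}

\subsection{Dimension drop algebras with a free end}\label{sub:free}
Let $O$ be an action on $\cO_\infty$ and let $G$ act on $C(G)$ by left translation. Put
$$J_O\coloneqq Z_{C(G)\otimes\cQ,\,O}.$$
Its elements are functions of $(g,t)\in G\times[0,1]$. Its fibres $\cQ$, $\cQ\otimes O$ and $O$ are simple, and all its tracial states factor through $t=0$.

The morphism $\ev_1\colon J_O\to O$ is a $\KK^G$-equivalence. Indeed, it is equivariantly semisplit, and its kernel is the mapping cone of $C(G)\otimes\cQ\to C(G)\otimes\cQ\otimes O$. This map is a $\KK^G$-equivalence, because $C(G)\otimes O\cong C(G)\otimes\cO_\infty$ equivariantly over $C(G)$.

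Let $\xi\colon A\to C\otimes Z_{\cQ,O}$ be a u.c.p.\ map, of which only $\xi_1\colon A\to C\otimes O$ is assumed to be equivariant. Then
$$\hat\xi(a)(g,t)\coloneqq g\cdot\xi_t(g^{-1}\cdot a)$$
defines an equivariant u.c.p.\ map $\hat\xi\colon A\to C\otimes J_O$ with $\ev_1\hat\xi=\xi_1$. It is multiplicative if $\xi$ is. In the same way, a unitary $w\in C\otimes Z_{\cQ,O}$ with $w(1)$ invariant gives the invariant unitary $\hat w(g,t)\coloneqq g\cdot w(t)$ in $C\otimes J_O$.

\section{Uniqueness}

In this section we show that the two factor embeddings of $Z_{\mf p,\mf q}$ become equivalent after a standard endomorphism (Propositions \ref{prop:susp} and \ref{prop:flip}). We also transfer uniqueness statements from $O$ to $J_O$ (Proposition \ref{prop:transfer}).

Write $P=M_{\mf p}$, $Q=M_{\mf q}$, $U=P\otimes Q$ and $J=Z_{\mf p,\mf q}$. The tensor legs of $U\otimes U$ are numbered $1,2,3,4$. For $0<\delta<1/2$ we use the cut-off functions
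$$b(t)\coloneqq\min(t/\delta,1),\qquad a(t)\coloneqq b(1-t).$$

\begin{lemma}\label{lem:rotation}
\begin{enumerate}[label=(\roman*)]
\item If $\sigma$ and $\sigma'$ are endomorphisms of $P$ and $Q$, the endomorphism of $J$ given fibrewise by $\sigma\otimes\sigma'$ is $\approx$-equivalent to $\id_J$.
\item Let $\kappa\colon J\to J\otimes U$ be given by $\kappa(f)(t)=1_U\otimes f(t)$. Then $\id_J\otimes1\approx\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a finite set $\cF\subseteq J$, choose $\delta$ so that its elements are almost constant on $[0,\delta]$ and on $[1-\delta,1]$.

For (i), choose paths $(u_r)$ and $(u'_r)$ of invariant unitaries starting at $1$ such that $\ad(u_1\otimes u_1')$ is close to $\sigma\otimes\sigma'$ on all values of elements of $\cF$. Then $t\mapsto u_{a(t)}\otimes u'_{b(t)}$ lies in $J^G$. It has the required effect, since on $[0,\delta]$ the elements of $\cF$ are close to $P\otimes1$, and on $[1-\delta,1]$ they are close to $1\otimes Q$.

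For (ii), use $t\mapsto S_{a(t)}T_{b(t)}$ in the same way. Here $(S_r)$ and $(T_r)$ are flip paths of large stages of $P$ and $Q$, placed in legs $1,3$ and $2,4$.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $(h_t)_{t\in[0,1]}$ be a path of Lebesgue contractions in a unital AF-algebra $B$, and let $\e>0$. Then there is a unitary path $(v_t)$ in $B$ with $v_0=1$ and $\norm{v_th_0v_t^*-h_t}<\e$ for all $t$.
\end{lemma}

\begin{proof}
Write $B$ as the limit of unital finite dimensional subalgebras $B_n$. Choose paths $h^{(n)}$ of positive contractions in $B_n$ converging uniformly to $h$. After a small perturbation, $h^{(n)}_t$ has simple eigenvalues in every matrix summand. So $h^{(n)}_t=w_td_tw_t^*$, where $(w_t)$ is a unitary path and $d_t$ is diagonal with increasing entries in each summand.

Normalized traces of summands of $B_n$, extended to states of $B$, accumulate only at tracial states as $n\to\infty$. Hence the distribution of $h_t^{(n)}$ in a summand tends to Lebesgue measure, uniformly in $t$ and in the summand. For large $n$, the $j$-th entry of $d_t$ in a summand $M_d$ is therefore within $\e/4$ of $j/d$. Put $v_t=w_tw_0^*$.
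\end{proof}

The next notion is an approximate form of \cite[Definition 4.10]{Sch}.

\begin{defn}
An endomorphism $\mu$ of $J$ is \emph{suspended} if for every finite $\cF\subseteq J$ and every $\e>0$ there is a unitary path $(v_t)_{t\in[0,1]}$ in $U^G$ with $v_0=1$ and
$$\norm{v_t\mu_0(f)v_t^*-\mu_t(f)}<\e\qquad(f\in\cF,\ t\in[0,1]).$$
\end{defn}

\begin{prop}\label{prop:susp}
Standard endomorphisms are suspended.
\end{prop}

\begin{proof}
Fix $\cF$ and $\e$. By Lemma \ref{lem:rotation}, choose a unitary $R\in(J\otimes U)^G$ which conjugates $f\otimes1$ to within $\e$ of $\kappa(f)$ for $f\in\cF$. Put $R_t=(\mu_t\otimes\id)(R)$ and $h_t=\mu_t(\iota)$.

The element $f(h_t)\coloneqq(\mu_t\otimes\id)\kappa(f)$ is the image of $f\in C([0,1])\otimes U$ under the functional calculus of $h_t$. Approximating $f$ by polynomials with coefficients in $U$, Lemma \ref{lem:paths} gives a unitary path $(v_t)$ in $U^G$ with $v_0=1$ such that $v_t\otimes1$ conjugates $f(h_0)$ to within $\e$ of $f(h_t)$.

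The path $R_t^*(v_t\otimes1)R_0$ starts at $1$ and conjugates $\mu_0(f)\otimes1$ to within $3\e$ of $\mu_t(f)\otimes1$. Now apply an isomorphism $\theta\colon U\otimes U\to U$ for which $\theta(x\otimes1)$ is close to $x$ on the compact set $\{\mu_t(f): f\in\cF,\ t\in[0,1]\}$.
\end{proof}

\begin{prop}\label{prop:flip}
If $\mu$ is suspended, then $\mu\otimes1\approx1\otimes\mu$ as morphisms $J\to J\otimes J$.
\end{prop}

\begin{proof}
Fix $\cF$ and $\e$, and a path $(v_t)$ as in the definition. In this proof ``close'' means up to a universal multiple of $\e$. Choose $\delta$ with $\norm{\mu_s(f)-\mu_t(f)}<\e$ for $|s-t|\le\delta$ and $f\in\cF$. After reparametrizing and perturbing, we may assume that $v_t=1$ on $[0,\delta]$, that $v_t=v_1$ on $[1-\delta,1]$, and that all $v_t$ lie in the tensor product of a stage of $P$ and a stage of $Q$. We take these stages so large that the product almost contains all $\mu_t(f)$. Let $(S_r)$ and $(T_r)$ be their flip paths, in legs $1,3$ and $2,4$. Define
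$$W(s,t)\coloneqq S_{a(t)}\,T_{b(t)}\,(v_tv_s^*)^{12}\;T^*_{b(t)(1-b(s))}\,S^*_{a(t)(1-a(s))},$$
where superscripts indicate legs. This is a continuous function with values in the invariant unitaries.

To see that $W\in J\otimes J$, we check the four sides of the square.
\begin{enumerate}[label=$\bullet$]
\item For $t=0$ both $T$-factors are $1$, so $W$ lies in legs $1,2,3$.
\item For $t=1$ both $S$-factors are $1$, so $W$ lies in legs $1,2,4$.
\item For $s=0$ we have $W=S_{a(t)}$ if $t\le\delta$, and $W=S_{a(t)}v_t^{14}$ if $t\ge\delta$. Both lie in legs $1,3,4$.
\item For $s=1$ we have $W=T_{b(t)}$ if $t\ge1-\delta$, and $W=T_{b(t)}(v_tv_1^*)^{32}$ if $t\le1-\delta$. Both lie in legs $2,3,4$.
\end{enumerate}

We now conjugate $\mu_s(f)^{12}$ by $W(s,t)$. The last factor is $1$ unless $s>1-\delta$, and then $\mu_s(f)^{12}$ is close to leg $2$, with which that factor commutes. Likewise the second to last factor is $1$ unless $s<\delta$, and then $\mu_s(f)^{12}$ is close to leg $1$. The middle factor carries $\mu_s(f)^{12}$ close to $\mu_t(f)^{12}$. Finally $S_{a(t)}T_{b(t)}$ carries this close to $\mu_t(f)^{34}$, as in Lemma \ref{lem:rotation}.
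\end{proof}

\begin{prop}\label{prop:transfer}
Let $A$ and $C$ be actions on $\cZ$ and let $O$ be an action on $\cO_\infty$. Let $(\varphi_k),(\psi_k)\colon A\to C$ be approximate morphisms with $(\varphi_k\otimes1)\approx(\psi_k\otimes1)$ in $C\otimes O$. Then $(\varphi_k\otimes1)\approx(\psi_k\otimes1)$ in $C\otimes B$, for every $G$-algebra $B$ which admits an approximate morphism $J_O\to B$.
\end{prop}

\begin{proof}
It suffices to treat $B=J_O$. In general one then applies a sufficiently late term of the approximate morphism to each implementing unitary and takes the polar part.

Let $u_k\in(C\otimes O)^G$ implement the given equivalence. Let $\cF\subseteq A$ be compact and $G$-invariant, and let $\e>0$. We forget the actions for a moment. Since $A\cong\cZ$, there are a unital embedding $\gamma\colon A\to\cQ$ and a unitary path $(S_r)$ in $A\otimes\cQ$ with $S_0=1$ and
$$\norm{S_1(x\otimes1)S_1^*-1\otimes\gamma(x)}<\e\qquad(x\in\cF).$$
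Since $C\otimes O\cong\cO_\infty$, there are unitary paths $(u_{k,r})_r$ from $u_k$ to $1$. Put $\Phi_k=\varphi_k\otimes\id_\cQ$ and $\Psi_k=\psi_k\otimes\id_\cQ$. In $C\otimes\cQ\otimes O$, concatenate the paths
$$r\mapsto\Psi_k(S_r)^*u_k\Phi_k(S_r)\qquad\text{and}\qquad r\mapsto\Psi_k(S_1)^*u_{k,r}\Phi_k(S_1).$$
The result starts at $u_k$, ends in $C\otimes\cQ\otimes1$, and is uniformly close to being unitary for large $k$.

The first path is uniformly asymptotic to $u_k$, because $u_k\Phi_k(y)-\Psi_k(y)u_k\to0$ for all $y\in A\otimes\cQ$. The second conjugates $\varphi_k(x)$ to within $2\e+o(1)$ of $\psi_k(x)$ for $x\in\cF$, because $\Phi_k(1\otimes\gamma(x))=\Psi_k(1\otimes\gamma(x))$ commutes with $u_{k,r}$.

Reversing the path and taking polar parts gives unitaries $w_k\in C\otimes Z_{\cQ,O}$ with $w_k(1)=u_k$. As $\cF$ is invariant and the maps are equivariant, the invariant unitary $\hat w_k$ conjugates $\varphi_k(x)\otimes1$ to within $2\e+o(1)$ of $\psi_k(x)\otimes1$ for $x\in\cF$.
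\end{proof}

\section{Existence}

Here we construct standard endomorphisms of $Z_{\mf p,\mf q}$ (Theorem \ref{th:standard}). We then use $J_O$ to turn actions on $\cO_\infty$ into actions on $\cZ$ (Theorem \ref{th:range}).

\begin{defn}
A supernatural representation $\mf q$ is \emph{ample} if for every representation $V\neq0$ and every $N\in\mathbb N$ there are $W\in\mf q$ and a representation $E$ with $N\cdot VE\le W\le(N+1)\cdot VE$.
\end{defn}

\begin{example}\label{ex:ample}
For trivial $G$, every $\mf q$ is ample. For any $G$ and any prime $p$, the set of all representations whose dimension is a power of $p$ is ample. Indeed, let $d=\dim V$ and write a large power of $p$ as $Nd^2m+r$ with $0\le r<Nd^2\le m$. Take $E=m\cdot\overline V$ and $W=N\cdot VE\oplus\C^r$, and note that $VE$ contains $m$ copies of the trivial representation.
\end{example}

\begin{lemma}\label{lem:cone}
If $\mf q$ is ample, then for every $\mf p$ there is an equivariant c.p.c.\ order zero map $\theta\colon M_{\mf p}\to M_{\mf q}$ such that $\theta(1)$ is a Lebesgue contraction in $M_{\mf q}^G$.
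\end{lemma}

\begin{proof}
Call $\theta\colon\End(V)\to M_{\mf q}$ \emph{$N$-fine} if, for some stage $\End(W)$, there is a decomposition $W=(V\otimes E\otimes\C^N)\oplus R$ with $R\le VE$ and
$$\theta(x)=\big(x\otimes1_E\otimes\mathrm{diag}(\tfrac1N,\tfrac2N,\dots,\tfrac NN)\big)\oplus0.$$
Such maps exist for all $V$ and $N$. Fineness is preserved by enlarging the stage and by restricting to a tensor factor of $\End(V)$. Under any tracial state of $M_{\mf q}^G$, the $N$ nonzero eigenvalues of $\theta(1)$ have equal weight, and $0$ has at most that weight.

Let $\theta$ be $N$-fine and $\theta'$ be $N'$-fine, with $N'\ge N$. We claim that they are conjugate up to $4/N$ by an invariant unitary in some stage. We may assume that both use the same $W$, with multiplicities $E$ and $E'$. Pass to the stage $\End(WW)$. There $\theta(x)=(x\otimes d)\oplus0$, where $d$ is an invariant operator on $X=N\cdot EW$. Similarly $\theta'$ is given by an operator $d'$ on $X'=N'\cdot E'W$. Put $Y=NN'\cdot VEE'$.

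If an irreducible representation has multiplicity $c$ in $Y$, then its multiplicities in $X$ and $X'$ lie between $c$ and $(1+1/N)c$. On its multiplicity space, $d$ has the eigenvalues $j/N$ with equal multiplicities. So the $i$-th largest eigenvalue is within $2/N$ of $\max(1-i/c,0)$, and the same holds for $d'$. Hence each of $\theta$ and $\theta'$ is within $2/N$ of a map $x\mapsto(x\otimes d_0)\oplus0$ supported on a copy of $VY$ in $WW$, with the same operator $d_0$ on $Y$. The complements of the two copies are isomorphic representations. This proves the claim.

Now exhaust $M_{\mf p}$ by an increasing sequence of stages $\End(V_n)$ and choose $2^n$-fine maps $\theta_n$ on them. After successive conjugations, $\theta_{n+1}$ is within $4\cdot2^{-n}$ of $\theta_n$ on $\End(V_n)$. The limit is the required map.
\end{proof}

\begin{theorem}\label{th:standard}
If $\mf p$ and $\mf q$ are ample, then $Z_{\mf p,\mf q}$ has a standard endomorphism.
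\end{theorem}

\begin{proof}
Let $P=M_{\mf p}$ and $Q=M_{\mf q}$. Take $\theta\colon Q\to P$ and $\theta'\colon P\to Q$ from Lemma \ref{lem:cone}, and put $h=\theta(1)$ and $k=1-\theta'(1)$.

Let $\tau$ be a tracial state on $(P\otimes Q)^G$. For a continuous function $g\ge0$, the functional $x\mapsto\tau(x\otimes g(k))$ on $P^G$ is positive and tracial. Hence the joint distribution of $h\otimes1$ and $1\otimes k$ is Lebesgue measure on the square. Let $F_s$ be the distribution function of $(x,y)\mapsto(1-s)x+sy$ on the square. Then
$$c_s\coloneqq F_s\big((1-s)\,h\otimes1+s\,1\otimes k\big)$$
is a path of Lebesgue contractions in $(P\otimes Q)^G$ from $h\otimes1$ to $1\otimes k$.

The pairs of order zero maps
$$x\mapsto(1-c_s)\otimes x\otimes1\quad(x\in P),\qquad y\mapsto c_s\otimes1\otimes y\quad(y\in Q)$$
define a path of morphisms $Z_{\mf p,\mf q}\to P\otimes Q\otimes P\otimes Q$. At $s=0$ the second map is $(\theta\otimes\id_Q)(1\otimes y)$, in legs $1,4$. Deform it to $\theta(y)$ in leg $1$, using the homotopy between the factor embeddings $Q\to Q\otimes Q$. Throughout the deformation its value at $1$ is $h$, and its range commutes with that of the first map. We arrive at a morphism into legs $1,3$. Symmetrically, $\theta'$ deforms the morphism at $s=1$ to a morphism into legs $2,4$.

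The concatenated path is a morphism $Z_{\mf p,\mf q}\to Z_{P\otimes P,Q\otimes Q}\cong Z_{\mf p,\mf q}$. It sends $\iota$ to a Lebesgue contraction in every fibre.
\end{proof}

\begin{theorem}\label{th:range}
Let $O$ be a Kirchberg $G$-algebra whose underlying algebra is $\cO_\infty$. Then there are an action $A_O$ on $\cZ$, an approximate morphism $(\nu_n)\colon J_O\to A_O$, and injective morphisms $\pi_n\colon J_O\to A_O\otimes\cO_\infty$ which are $\KK^G$-equivalences, such that
$$\norm{\nu_n(f)\otimes1-\pi_n(f)}\to0\qquad(f\in J_O).$$
In particular, there is a unital $\KK^G$-equivalence between $A_O$ and $O$.
\end{theorem}

\begin{proof}
Write $J=J_O$. Let $\tau_0$ be the invariant tracial state on $J$ given by Haar measure at $t=0$.

\textbf{(I)} We first find u.c.p.\ maps $\alpha_k\colon J\to\cQ$, not equivariant, which are asymptotically multiplicative and asymptotically isometric and satisfy $\tau_\cQ\alpha_k\to\tau_0$.

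We have $J\subseteq C(G)\otimes\cQ\otimes Z_{\C,O}$. The unitized cone $Z_{\C,O}$ is quasidiagonal (\cite{V}), so it has asymptotically multiplicative and isometric u.c.p.\ maps into $\cQ$. Its only tracial state is $\ev_0$, so their traces converge to $\ev_0$. On $C(G)$ use direct sums of point evaluations at an equidistributed sequence, and on $\cQ$ use the identity. Let $\alpha_k$ be the tensor product of these maps, restricted to $J$. Along any free ultrafilter, the induced $\ast$-homomorphism on the tensor product kills no nonzero elementary tensor. So it is injective by the slice lemma (\cite[Lemma 4.1.9]{R}).

\textbf{(II)} By \ref{K2}, choose an injective morphism $\beta\colon J\to O$ with the $\KK^G$-class of $\ev_1$. Without the action, $\C\to J$ is a KK-equivalence. So \ref{K3} applies to the two embeddings of $J$ in the ultrapower of $\cQ\otimes O$ given by $(\alpha_k\otimes1)$ and $1\otimes\beta$. After passing to a subsequence, we get unitaries $u_k\in\cQ\otimes O$ with
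$$\norm{u_k(1\otimes\beta(f))u_k^*-\alpha_k(f)\otimes1}\to0\qquad(f\in J).$$
Choose unitary paths with $u_{k,t}=u_k$ for $t\le1/2$ and $u_{k,1}=1$. By \ref{sub:ssa}, choose a path of unital $\ast$-homomorphisms $j_t\colon O\to O\otimes\cO_\infty$ with $j_0(O)\subseteq1\otimes\cO_\infty$ and $j_t=\id\otimes1$ for $t\ge1/2$. With $c(t)=\min(2t,1)$ and $\sigma_{k,t}=\ad(u_{k,t})\circ(1\otimes\beta)$, put
$$\xi_{k,t}\coloneqq(1-c(t))\,\alpha_k\otimes1+c(t)\,\sigma_{k,t},\qquad \eta_{k,t}\coloneqq(\id_\cQ\otimes j_t)\circ\sigma_{k,t}.$$
This defines u.c.p.\ maps $\xi_k\colon J\to Z_{\cQ,O}$ and $\ast$-homomorphisms $\eta_k\colon J\to Z_{\cQ,O}\otimes\cO_\infty$, all equivariant at $t=1$. For $t\ge1/2$ we have $\eta_{k,t}=\xi_{k,t}\otimes1$. For $t\le1/2$ both sides are uniformly asymptotic to $\alpha_k\otimes1\otimes1$.

Hence the maps $\varphi_k\coloneqq\hat\xi_k\colon J\to J$ of \ref{sub:free} satisfy $\varphi_k(f)\otimes1-\hat\eta_k(f)\to0$. The morphism $\hat\eta_k$ is injective in every fibre. It is a $\KK^G$-equivalence, since $\ev_1\hat\eta_k=\beta\otimes1$. Since $\varphi_k(f)(g,0)=\alpha_k(g^{-1}\cdot f)$, we also have $\tau(\varphi_k(f))\to\tau_0(f)$ uniformly in $\tau\in T(J)$.

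Take isomorphisms $\theta_k\colon\cO_\infty\otimes\cO_\infty\to\cO_\infty$ with $\theta_k(1\otimes x)\to x$, and put
$$\rho_k\coloneqq(\id_J\otimes\theta_k)\circ(\hat\eta_k\otimes\id)\colon J\otimes\cO_\infty\to J\otimes\cO_\infty.$$
These morphisms are $\KK^G$-equivalences and send nonzero elements to full elements. We identify $J$ with $J\otimes1$ and write $\varphi_k$ also for $\varphi_k\otimes\id$. Then $\rho_k-\varphi_k\to0$ pointwise.

\textbf{(III)} Fix a dense sequence in $J\otimes\cO_\infty$ which contains a dense subset of $J$. We recursively choose a finite set $\cF_n\subseteq J\otimes\cO_\infty$, a number $0<\e_n\le\e_{n-1}/2$, and a term of our sequence, renamed $(\varphi_n,\rho_n)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\cF_n$ contains $\cF_{n-1}$, $\rho_{n-1}(\cF_{n-1})$, and the images of the first $n$ terms of the dense sequence under $\varphi_{n-1}\cdots\varphi_m$ and $\rho_{n-1}\cdots\rho_m$ for all $m\le n$;
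\item $\norm{\rho_n(y)-\varphi_n(y)}<\e_n$ for $y\in\cF_n$;
\item $|\tau(\varphi_n(f))-\tau_0(f)|<\e_n$ for $f\in\cF_n\cap J$ and $\tau\in T(J)$.
\end{enumerate}
At each step we may enlarge $\cF_n$ and shrink $\e_n$ before choosing $\varphi_n$.

Define maps $\varphi_{n,\infty}$ and $\rho_{n,\infty}$ into $\ell^\infty(J\otimes\cO_\infty)/c_0(J\otimes\cO_\infty)$ by $\varphi_{n,\infty}(y)=[(\varphi_l\cdots\varphi_n(y))_{l\ge n}]$, and likewise for $\rho$. A telescoping sum gives
\begin{equation}\label{eq:close}
\norm{\rho_{n,\infty}(y)-\varphi_{n,\infty}(y)}\le2\e_n\qquad(y\in\cF_n).
\end{equation}
By (a), the images of the $\rho_{n,\infty}$ and the images of the $\varphi_{n,\infty}$ have the same closed union $L$. The first description shows that $L=\varinjlim(J\otimes\cO_\infty,\rho_n)$. So $L$ is simple and nuclear, and each $\rho_{n,\infty}$ is an injective $\KK^G$-equivalence.

The second description shows that $L$ is the closed span of $B\otimes\cO_\infty$ inside $(\ell^\infty(J)/c_0(J))\otimes\cO_\infty$, where $B$ is the closure of $\bigcup_n\varphi_{n,\infty}(J)$. Slice maps show that $B\otimes1$ is the intersection of $L$ with the first tensor factor. Thus $B$ is a $G$-algebra with $B\otimes\cO_\infty=L$. In particular it is simple and nuclear.

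\textbf{(IV)} A limit of $\tau_0$ along an ultrafilter is a tracial state on $B$. We arrange that it is the only one. By \eqref{eq:close}, $\varphi_{n+1,\infty}$ can be made as multiplicative as we please on any finite subset of $J$ chosen after $\varphi_n$. By weak$^*$-compactness we may therefore assume that, for each $\tau\in T(B)$, the state $\tau\circ\varphi_{n+1,\infty}$ is within $\e_n$ of a tracial state of $J$ on $\varphi_n(\cF_n\cap J)$. By (c),
$$|\tau(\varphi_{n,\infty}(f))-\tau_0(f)|\le2\e_n\qquad(f\in\cF_n\cap J).$$
By (a), this determines $\tau$ on a dense subset of $B$.

Put $A_O=B\otimes\cZ$. It is unital, simple, nuclear, $\cZ$-stable and monotracial, and its unit inclusion is a KK-equivalence. By the classification theorem (\cite[Corollary D]{CETWW}), its underlying algebra is $\cZ$. The restrictions of $\varphi_{n,\infty}$ and $\rho_{n,\infty}$ to $J$, tensored with $1_\cZ$, are the required maps $\nu_n$ and $\pi_n$.
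\end{proof}

\section{Strongly self-absorbing models}

We now prove the equivariant form of Schemaitat's theorem (Theorem \ref{th:SSA}). We then construct the model $\cZ_G$ and classify the actions on $\cZ$ which absorb it (Theorem \ref{th:class}).

\begin{theorem}\label{th:SSA}
Let $\mf p$ and $\mf q$ be supernatural representations of $G$, and let $(\mu_n)$ be a sequence of suspended endomorphisms of $Z_{\mf p,\mf q}$, for instance standard ones. Then
$$A\coloneqq\varinjlim(Z_{\mf p,\mf q},\mu_n)$$
is a strongly self-absorbing $G$-algebra, and its conjugacy class does not depend on the sequence.

If $\mf p$ and $\mf q$ are ample, standard sequences exist. If moreover the dimensions occurring in $\mf p$ are coprime to those occurring in $\mf q$, then $A$ is an action on $\cZ$. For every $G$ one can choose $\mf p$ and $\mf q$ so that this action is faithful.
\end{theorem}

\begin{proof}
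Let $J=Z_{P,Q}$ with $P=M_{\mf p}$ and $Q=M_{\mf q}$. Restriction to the diagonal of the square gives a morphism
$$m\colon J\otimes J\to Z_{P\otimes P,Q\otimes Q}\cong J.$$
By Lemma \ref{lem:rotation}(i) we have $m\circ(\id\otimes1)\approx\id\approx m\circ(1\otimes\id)$.

Let $\mu$ be suspended and put $\nu=m\circ(\mu\otimes\mu)$. Then $\nu\circ(\id\otimes1)\approx\mu$. Proposition \ref{prop:flip}, applied in the second and fourth factors of $J^{\otimes4}$, gives
$$(\id\otimes1)\circ\nu=(m\otimes m)\circ(\mu\otimes\mu\otimes1\otimes1)\approx(m\otimes m)\circ(\mu\otimes1\otimes1\otimes\mu)\approx\mu\otimes\mu.$$
Thus the maps $\id\otimes1$ and $m\circ(\mu_n\otimes\mu_n)$ intertwine the systems $(J,\mu_n)$ and $(J\otimes J,\mu_n\otimes\mu_n)$ up to $\approx$. By \cite[Corollary 2.3.3]{R}, the induced map $\id\otimes1\colon A\to A\otimes A$ is $\approx$-equivalent to an isomorphism. The algebra $A$ is not $\C$, since $J$ has no characters.

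For any endomorphism $\varphi$ of $J$, Proposition \ref{prop:flip} also gives
$$\varphi\mu\approx m(\varphi\otimes\id)(\mu\otimes1)\approx m(\varphi\otimes\id)(1\otimes\mu)\approx\mu.$$
If $(\mu_n')$ is a second sequence, then $\mu_n'\mu_n\approx\mu_n$ and $\mu_{n+1}\mu_n'\approx\mu_n'$. So the two systems intertwine, and their limits are conjugate.

Existence is Theorem \ref{th:standard}. A standard endomorphism is also standard for the trivial group, so in the coprime case the underlying algebra is $\cZ$ (\cite[Theorem 3.4]{RW}, \cite[Theorem 5.8]{Sch}). For the last claim, use Example \ref{ex:ample} with the primes $2$ and $3$. Then $G$ acts faithfully on $J$. Standard endomorphisms are injective, since they pull back the Lebesgue trace to a faithful trace.
\end{proof}

\begin{defn}
By \ref{K1} and \ref{K2}, there is a unique Kirchberg $G$-algebra $\cO_G$ for which $\C\to\cO_G$ is a $\KK^G$-equivalence. Its underlying algebra is $\cO_\infty$, and $\cO_G\otimes\cO_G\cong\cO_G$. Let $A_0\coloneqq A_{\cO_G}$ be as in Theorem \ref{th:range}, and put
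$$\cZ_G\coloneqq A_0^{\otimes\infty}.$$
\end{defn}

\begin{prop}
$\cZ_G$ is a faithful strongly self-absorbing action on $\cZ$, and $\C\to\cZ_G$ is a $\KK^G$-equivalence.
\end{prop}

\begin{proof}
The map $\C\to A_0$ is a $\KK^G$-equivalence, hence so is $\C\to\cZ_G$. The action is faithful because $J_{\cO_G}$ embeds in $A_0\otimes\cO_\infty$.

The two factor embeddings $A_0\to A_0\otimes A_0$ have the same $\KK^G$-class. By \ref{K2} they are $\approx$-equivalent in $A_0\otimes A_0\otimes\cO_G$. By Proposition \ref{prop:transfer} they are $\approx$-equivalent in $A_0\otimes A_0\otimes A_0$. In $\cZ_G\otimes\cZ_G$ we can therefore move the first $n$ factors of $\cZ_G\otimes1$ to $1\otimes\cZ_G$ one at a time, using a factor of index $n+1$ as the third copy. So the two factor embeddings of $\cZ_G$ are $\approx$-equivalent, and $\cZ_G\cong\cZ_G^{\otimes\infty}$ is strongly self-absorbing by \ref{sub:ssa}.
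\end{proof}

\begin{lemma}\label{lem:morphisms}
Let $A$ and $C$ be actions on $\cZ$, with $C$ being $\cZ_G$-stable.
\begin{enumerate}[label=(\roman*)]
\item If approximate morphisms $A\to C$ satisfy $(\varphi_k\otimes1)\approx(\psi_k\otimes1)$ in $C\otimes\cO_G$, then $(\varphi_k)\approx(\psi_k)$.
\item For every morphism $\varphi\colon A\to C\otimes\cO_G$ there is a morphism $\lambda\colon A\to C$ with $\lambda\otimes1\approx\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Proposition \ref{prop:transfer} the equivalence holds in $C\otimes\cZ_G$. Return to $C$ by isomorphisms $\theta_k$ as in \ref{sub:ssa}, chosen to converge fast enough.

(ii) Let $J=J_{\cO_G}$, and let $\varphi_{13}$ denote $\varphi$ placed in the outer factors of $C\otimes\cZ_G\otimes\cO_G$. By \ref{sub:ssa} it suffices to find $\lambda\colon A\to C\otimes\cZ_G$ with $\lambda\otimes1\approx\varphi_{13}$.

Without the actions, $\varphi$ is homotopic inside $C\otimes\cQ\otimes\cO_G$ to a unital embedding in $C\otimes\cQ\otimes1$. By \ref{sub:free}, this homotopy gives a morphism $\zeta\colon A\to C\otimes J$ with $\ev_1\zeta=\varphi$. Take $\nu_n$ and $\pi_n$ from Theorem \ref{th:range}. Using $A_0\subseteq\cZ_G$ and a morphism $\cO_\infty\to\cO_G$ from \ref{K2}, regard them as maps into $\cZ_G$ and $\cZ_G\otimes\cO_G$. Put $\lambda_n=(\id_C\otimes\nu_n)\zeta$.

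Since $\C\to J$ is a $\KK^G$-equivalence, $\pi_n$ has the same class as $1\otimes\ev_1$. Hence $(\id_C\otimes\pi_n)\zeta\approx\varphi_{13}$ for each $n$, by \ref{K2}. These morphisms are asymptotic to $\lambda_n\otimes1$, so $(\lambda_n\otimes1)\approx\varphi_{13}$.

By (i), any two subsequences of $(\lambda_n)$ are $\approx$-equivalent. Thus, given a finite set and $\e>0$, any two sufficiently late terms are conjugate by an invariant unitary up to $\e$ on that set. After passing to a subsequence and conjugating successively, $(\lambda_n)$ converges pointwise. The limit is a morphism $\lambda$ with $\lambda\otimes1\approx\varphi_{13}$.
\end{proof}

\begin{theorem}\label{th:class}
Let $G$ be a compact metrizable group.
\begin{enumerate}[label=(\roman*)]
\item Two $\cZ_G$-stable actions $A$ and $C$ on $\cZ$ are conjugate if and only if there is a unital $\KK^G$-equivalence between them.
\item A $G$-algebra $L$ is unitally $\KK^G$-equivalent to such an action if and only if $\C\to L$ is a KK-equivalence after forgetting the action.
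\item Such an action $A$ is strongly self-absorbing if $\id\otimes1\colon A\to A\otimes A$ is a $\KK^G$-equivalence.
\item Among the actions on $\cZ$ whose unit inclusion is a $\KK^G$-equivalence, $\cZ_G$ is the unique one which absorbs all the others.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $x\in\KK^G(A,C)$ be a unital equivalence. By \ref{K2}, represent $x$ and $x^{-1}$ by morphisms $\varphi\colon A\to C\otimes\cO_G$ and $\varphi'\colon C\to A\otimes\cO_G$. Choose $\lambda$ and $\lambda'$ for them by Lemma \ref{lem:morphisms}(ii). In $A\otimes\cO_G\otimes\cO_G$ we have
$$\lambda'\lambda\otimes1\otimes1\approx(\varphi'\otimes\id)\varphi\approx\id_A\otimes1\otimes1,$$
the last step by \ref{K2}. Lemma \ref{lem:morphisms}(i) gives $\lambda'\lambda\approx\id_A$, and symmetrically $\lambda\lambda'\approx\id_C$. So $\lambda$ is $\approx$-equivalent to an isomorphism. The converse is clear.

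(ii) The condition is clearly necessary. If it holds, choose $L\to O$ as in \ref{K1}. The underlying algebra of $O$ is $\cO_\infty$ by the Kirchberg-Phillips theorem, and $A_O\otimes\cZ_G$ is as required.

(iii) In the proof of (i), take $C=A\otimes A$, $\lambda=\id\otimes1$ and $\varphi=\lambda\otimes1$.

(iv) If $D$ is such an action, then $D\otimes\cZ_G\cong\cZ_G$ by (i). If $D$ also absorbs $\cZ_G$, then $D\cong\cZ_G$.
\end{proof}

\section{The bootstrap class}\label{sec:bootstrap}

In this section $G$ is a compact Lie group, and objects of $\KK^G$ need not be unital or nuclear. We determine the strongly self-absorbing actions in the bootstrap class (Theorem \ref{th:spec}) and settle the conjecture of \cite{IO} for these groups.

The class $\cB_G$ is the localizing subcategory generated by the algebras $\mathrm{Ind}_H^GM_n$, for closed subgroups $H$ acting on $M_n$. By \cite[Section 3]{DEM}, these generators are dualizable, and $\cB_G$ consists of the objects equivalent to actions on type I algebras. So $\cB_G$ is closed under tensor products and restriction, and $X\in\cB_G$ is zero if and only if $\K^G_*(X\otimes B)=0$ for all $B$. The ring $R(G)$ is finitely generated, and $R(H)$ is a finite $R(G)$-module (\cite{Se}). We write $I$ for the kernel of $\dim\colon R(G)\to\mathbb Z$, and $V(\mf a)$ for the set of primes containing $\mf a$.

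For $x\in R(G)$, let $X/x$ be the cone of multiplication by $x$ on $X$. The element $x^2$ acts as zero on it. Localizations $X[S^{-1}]$ and $X_{\mf r}$ are homotopy colimits of multiplication maps. They localize all the modules $\K^G_*(X\otimes B)$.

\begin{defn}
A \emph{point} of $G$ is a pair $(H,\mf s)$, where $H$ is a closed abelian subgroup and $\mf s$ is a prime of $R(H)=\mathbb Z[\widehat H]$ such that $\widehat H$ injects into the residue field $\Bbbk$ of $\mf s$. It lies \emph{over} the preimage of $\mf s$ in $R(G)$.

For a point we have $\widehat H\cong\mathbb Z^r\times\mathbb Z/m$ with $m$ invertible in $\Bbbk$. So $H$ is topologically generated by one element, and $R(H)_{\mf s}$ is regular. Choose a regular system of parameters $x_1,\dots,x_d\in\mf s$ and put
$$k\coloneqq\C_{\mf s}\otimes\C/x_1\otimes\dots\otimes\C/x_d\in\cB_H,$$
with its canonical map $i\colon\C\to k$. For $X\in\cB_G$, the product $X\otimes k$ is formed in $\cB_H$.
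\end{defn}

\begin{lemma}\label{lem:field}
We have $\K_0^H(k)=\Bbbk$ and $\K_1^H(k)=0$. Elements of $\mf s$ act as zero on $k$, and all other elements act invertibly. The map $i\otimes\id_k$ has a left inverse $\omega\colon k\otimes k\to k$. For $X\in\cB_H$, the assignment $f\mapsto\K_0^H(\omega\circ(f\otimes\id_k))$ is a bijection
$$\KK^H(X,k)\to\mathrm{Hom}_\Bbbk(\K_0^H(X\otimes k),\Bbbk).$$
\end{lemma}

\begin{proof}
The K-theory is computed from the regular sequence. Multiplication by $x_j$ on $\C_{\mf s}/x_j$ vanishes on $\C_{\mf s}$, so it factors through an element of $\KK_1^H(\C_{\mf s},\C_{\mf s}/x_j)=\K_1^H(\C_{\mf s}/x_j)=0$. Thus each $x_j$, and with it all of $\mf s$, acts as zero on $k$. So the triangles defining the $\C/x_j$ split after tensoring with $k$, and we obtain $\omega$.

Both sides of the last map are cohomological in $X$ and turn sums into products, so it suffices to check generators. The claim is clear for $\C$ and its suspension. If $H$ acts on $M_n$, the corresponding central extension of $H$ by $\mathbb T$ is abelian, because $H$ has a topological generator. So the action comes from a representation, and $M_n$ is equivalent to $\C$. If $H'\subsetneq H$, choose a character $\chi\ne1$ which is trivial on $H'$. Then $1-\chi$ acts as zero on $\mathrm{Ind}_{H'}^HM_n$ and invertibly on $k$, so both sides vanish.
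\end{proof}

\begin{lemma}\label{lem:detect}
\begin{enumerate}[label=(\roman*)]
\item If $X\in\cB_G$ is nonzero, there is a point with $X\otimes k\neq0$ for every choice of parameters. The prime below it contains every element that acts nilpotently on $X$, and no element that acts invertibly.
\item Over every prime $\mf r$ of $R(G)$ there is a point, and it is unique up to conjugacy.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a minimal closed subgroup $H$ on which $X$ is nonzero. Then $X\otimes C(H/H')=0$ for $H'\subsetneq H$. Hence $X\otimes C(M)=0$ for every compact smooth $H$-manifold $M$ without fixed points, since $M$ is a finite $H$-CW complex (\cite{Il}).

For a representation $W\neq0$ of $H$, the Dolbeault operator on the projective space $\mathbb P(W)$ has index $1$. So $\C$ is a retract of $C(\mathbb P(W))$ in $\KK^H$, and $\mathbb P(W)$ must have a fixed point. Therefore every irreducible representation is one dimensional, and $H$ is abelian. The unit circle of a character $\chi\neq1$ has no fixed point. By Bott periodicity, $1-\chi$ acts invertibly on $X$.

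Choose $B$ with $N\coloneqq\K^H_*(X\otimes B)\ne0$, and a minimal prime $\mf s$ in the support of $N$. Then $N_{\mf s}\neq0$, and each of its elements is killed by a power of $\mf s$. No $1-\chi$ with $\chi\ne1$ lies in $\mf s$, so $(H,\mf s)$ is a point. Multiplication by $x_1$ on $N_{\mf s}$ has nonzero kernel. So the K-theory of the cone is again nonzero and $\mf s$-power torsion. Repeating this gives $\K_*^H(X\otimes B\otimes k)\neq0$. The last assertion follows from Lemma \ref{lem:field}.

(ii) Let $y_1,\dots,y_n$ generate $\mf r$, and put $K(\mf r)\coloneqq\C/y_1\otimes\dots\otimes\C/y_n$. By Nakayama's lemma, $\K^G_*(K(\mf r))_{\mf r}\neq0$. Applying (i) to $K(\mf r)_{\mf r}$ gives a point over $\mf r$.

Given two points $(H_l,\mf s_l)$ over $\mf r$, embed their residue fields in one extension field $\Omega$ of the residue field of $\mf r$. The subgroup $\Lambda\subseteq\Omega^\times$ generated by $\widehat H_1$ and $\widehat H_2$ is finitely generated with cyclic torsion. So it embeds in $\mathbb T$. The resulting injective characters of $\widehat H_l$ are topological generators $g_l\in H_l$.

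Let $W$ be a representation of $G$. The images in $\Omega$ of its weights for $H_l$ have as elementary symmetric functions the images of the exterior powers of $W$. These do not depend on $l$. So the two multisets of weights agree in $\Lambda$, and $g_1$ and $g_2$ have the same eigenvalues on $W$. Hence $g_1$ and $g_2$ are conjugate in $G$. The conjugation identifies $H_1$ with $H_2$, compatibly with the embeddings of their duals in $\Omega^\times$. So it identifies $\mf s_1$ with $\mf s_2$.
\end{proof}

For each prime $\mf r$, fix a point over it and a corresponding object $k(\mf r)$. By the lemma, these objects detect whether an object of $\cB_G$ is zero. Call $\eta\colon\C\to D$ in $\cB_G$ \emph{idempotent} if $\eta\otimes\id_D$ is invertible, and put
$$Y(D)\coloneqq\{\mf r\in\Spec R(G): D\otimes k(\mf r)=0\}.$$
The unit inclusion of a strongly self-absorbing $D\in\cB_G$ is idempotent. Indeed, $\approx$-equivalent morphisms agree on all the groups $\K^G_*(\,\cdot\otimes B)$.

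\begin{prop}\label{prop:idem}
Let $\eta\colon\C\to D$ be idempotent, with exact triangle $F\xrightarrow{\epsilon}\C\xrightarrow{\eta}D$. Then $F\otimes k(\mf r)=0$ if and only if $\mf r\notin Y(D)$. The set $Y(D)$ is specialization closed, that is, $\mf r\in Y(D)$ implies $V(\mf r)\subseteq Y(D)$.
\end{prop}

\begin{proof}
Let $k=k(\mf r)$. As $k\ne0$, the objects $F\otimes k$ and $D\otimes k$ do not both vanish. The map $\Bbbk\to\K_0^H(D\otimes k)$ induced by $\eta$ is either zero or injective.

If it is zero, then $\eta\otimes i=0$. Tensor with $D\otimes k$ and use that $\eta\otimes\id_D$ is invertible. This gives $i\otimes\id_{D\otimes k}=0$. That map is split injective by Lemma \ref{lem:field}, so $D\otimes k=0$.

If it is injective, then $\epsilon\otimes\id_k=\omega\circ(i\epsilon\otimes\id_k)$ is zero on $\K_0^H$. So $i\epsilon=0$ by Lemma \ref{lem:field}. Since $F\otimes D=0$, the map $\epsilon\otimes\id_F$ is invertible. The same argument now gives $F\otimes k=0$.

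Suppose that $Y(D)$ is not specialization closed. As $R(G)$ has finite Krull dimension, there are primes $\mf r\subsetneq\mf r'$ with no prime strictly between them, such that $\mf r\in Y(D)$ and $\mf r'\notin Y(D)$. Choose $x\in\mf r'\setminus\mf r$ and put $X=K(\mf r)_{\mf r'}$. By Lemma \ref{lem:detect}(i), only $\mf r'$ could detect $F\otimes X/x$, and only $\mf r$ could detect $D\otimes X[x^{-1}]$. So both objects vanish.

Let $N$ be the image of $\K_*^G(F\otimes X)$ in the finitely generated $R(G)_{\mf r'}$-module $\K_*^G(X)$. The first vanishing gives $xN=N$, so $N=0$ by Nakayama's lemma. The second gives $N[x^{-1}]=\K_*^G(X)[x^{-1}]$. This contradicts $\K^G_*(X)_{\mf r}\neq0$.
\end{proof}

\begin{theorem}\label{th:spec}
Let $G$ be a compact Lie group. The assignment $D\mapsto Y(D)$ induces bijections
\begin{enumerate}[label=(\roman*)]
\item from the strongly self-absorbing $G$-algebras in $\cB_G$, up to unital $\KK^G$-equivalence, to the specialization closed subsets of $\Spec R(G)$;
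\item from the strongly self-absorbing Kirchberg $G$-algebras in $\cB_G$, up to conjugacy, to the same subsets;
\item from the $\cZ_G$-stable strongly self-absorbing actions on $\cZ$ in $\cB_G$, up to conjugacy, to the specialization closed subsets disjoint from $V(I)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $D$ and $D'$ be idempotent with $Y(D)=Y(D')$. By Proposition \ref{prop:idem} and Lemma \ref{lem:detect}, we have $F\otimes D'=0=F'\otimes D$. So the maps $D\to D\otimes D'\leftarrow D'$ are unital equivalences. Together with \ref{K2} and Theorem \ref{th:class}(i), this proves injectivity in all three cases.

For surjectivity, call a unital nuclear $L\in\cB_G$ a \emph{model for $Y$} if $L\otimes k(\mf r)=0$ for $\mf r\in Y$, and $k(\mf r)\to L\otimes k(\mf r)$ is invertible for $\mf r\notin Y$. By Lemma \ref{lem:detect}, such an $L$ is idempotent with $Y(L)=Y$.

Every $x\in R(G)$ is the class of a nonzero invariant projection $p$ in some $\End(W)\otimes\cO_\infty$. The corner $M_x$ cut out by $p$ is $\KK^G$-equivalent to $\C$, and its unit corresponds to $x$. So $M_x^{\otimes\infty}$ represents $\C[x^{-1}]$ and is a model for $V(x)$ (cf.\ \cite[Section 3]{IO}).

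If $L$ and $L'$ are models for $Y$ and $Y'$, then $Z_{L,L'}$ is a model for $Y\cap Y'$. Indeed, the kernel of $\ev_1\colon Z_{L,L'}\to L'$ is the mapping cone of $L\to L\otimes L'$. So $\ev_1\otimes\id_{k(\mf r)}$ is invertible if $\mf r\in Y$ or $\mf r\notin Y'$. Symmetrically, $\ev_0\otimes\id_{k(\mf r)}$ is invertible if $\mf r\in Y'$ or $\mf r\notin Y$. These two statements cover all cases. Hence every closed set has a model.

A countable tensor product of models is a model for the union, and $\Spec R(G)$ is countable. So every specialization closed set $Y$ has a model $L$. Choose $L\to O$ as in \ref{K1}. Then $\id\otimes1\colon O\to O\otimes O$ is a $\KK^G$-equivalence, and $O$ is strongly self-absorbing by \ref{K2}. This proves (i) and (ii).

The points over the primes in $V(I)$ are those with $H$ trivial. By Proposition \ref{prop:idem} and Lemma \ref{lem:detect} for the trivial group, $Y\cap V(I)=\emptyset$ if and only if $\C\to L$ is a KK-equivalence after forgetting the action. Now (iii) follows from Theorem \ref{th:class}(ii) and (iii).
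\end{proof}

Conjecture A of \cite{IO} asks that, for every strongly self-absorbing $D\in\cB_G$ and every compact object $B$, the unit induce isomorphisms $S^{-1}\KK^G_*(B,\C)\cong\KK_*^G(B,D)$. Here $S$ is the set of elements of $R(G)$ which become invertible in $\K_0^G(D)$. This holds for $D$ if and only if $D$ is unitally $\KK^G$-equivalent to a localization of $\C$ (\cite[Section 3]{IO}).

\begin{cor}\label{cor:IO}
The conjecture of Izumi and Ohara holds for every finite group. For every infinite compact Lie group it fails for some action on $\cZ$.
\end{cor}

\begin{proof}
We have $Y(\C[S^{-1}])=\bigcup_{x\in S}V(x)$. By the first paragraph of the proof of Theorem \ref{th:spec}, the conjecture holds for $D$ if and only if $Y(D)$ is a union of sets $V(x)$.

Let $G$ be finite. We show that every closed set $V(\mf a)$ has the form $V(x)$. The ring $R=R(G)$ is an order in a product of number fields. Let $\widetilde R$ be the maximal order, and choose an integer $N\geq1$ with $N\widetilde R\subseteq R$. Class groups are finite, so $\mf a^h\widetilde R=y\widetilde R$ for some $h\ge1$ and $y\in\widetilde R$. Some power $x$ of $y$ is idempotent in the finite ring $\widetilde R/N\widetilde R$. Whether this idempotent vanishes at a prime depends only on whether the prime of $R$ below it contains $\mf a$. So the idempotent comes from the artinian subring $R/N\widetilde R$, and $x\in R$. By lying over, $V(x)=V(\mf a)$.

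Let $G$ be infinite and choose a circle subgroup. The image $R'$ of $R(G)$ in $R(\mathbb T)=\mathbb Z[z^{\pm1}]$ is a finitely generated domain over which $R(\mathbb T)$ is finite. So all maximal ideals of $R'$ have height two, and their intersection is zero. The image of $I$ in $R'$ is nonzero. Hence $R(G)$ has a maximal ideal $\mf m\not\supseteq I$ of height at least two. By Krull's principal ideal theorem, $\{\mf m\}$ is not of the form $V(x)$. Theorem \ref{th:spec}(iii) gives a strongly self-absorbing action on $\cZ$ with $Y=\{\mf m\}$.
\end{proof}

\begin{example}
Let $G=\mathbb T$, $R=\mathbb Z[z^{\pm1}]$, $x=1+z+z^2$ and $\mf m=(2,x)$. The corresponding strongly self-absorbing action $D$ on $\cZ$ is $\KK^{\mathbb T}$-equivalent to the dimension drop algebra with ends $M_{2^\infty}$ and $\End(1\oplus z\oplus z^2)^{\otimes\infty}$. The Mayer-Vietoris sequence gives
$$\K_0^{\mathbb T}(D)=R,\qquad \K_1^{\mathbb T}(D)=R[\tfrac1{2x}]\big/\big(R[\tfrac12]+R[\tfrac1x]\big)\neq0.$$
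The second group is torsion, in agreement with the rational result of \cite{IO}.
\end{example}

\begin{thebibliography}{CETWW}

\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $\cstar$-algebras}, Math. Ann. 307 (1997).

\bibitem[CETWW]{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $\cstar$-algebras}, Invent. Math. 224 (2021).

\bibitem[DW]{DW} M. Dadarlat and W. Winter, \emph{On the KK-theory of strongly self-absorbing $\cstar$-algebras}, Math. Scand. 104 (2009).

\bibitem[DEM]{DEM} I. Dell'Ambrogio, H. Emerson and R. Meyer, \emph{An equivariant Lefschetz fixed-point formula for correspondences}, Doc. Math. 19 (2014).

\bibitem[DM]{DM} I. Dell'Ambrogio and R. Martos, \emph{Stratification in equivariant Kasparov theory}, preprint.

\bibitem[DS]{DS} I. Dell'Ambrogio and D. Stanley, \emph{Affine weakly regular tensor triangulated categories}, Pacific J. Math. 285 (2016).

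\bibitem[Gab]{Gab} J. Gabe, \emph{Classification of $\cO_\infty$-stable $\cstar$-algebras}, Mem. Amer. Math. Soc. 293 (2024).

\bibitem[GS]{GS} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg-Phillips theorem}, Acta Math. 232 (2024).

\bibitem[Gar]{Gar} E. Gardella, \emph{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.

\bibitem[GH]{GH} E. Gardella and I. Hirshberg, \emph{Strongly outer actions of amenable groups on $\cZ$-stable $\cstar$-algebras}, arXiv:1811.00447.

\bibitem[Gh]{Gh} S. Ghasemi, \emph{Strongly self-absorbing $\cstar$-algebras and Fra\"iss\'e limits}, Bull. Lond. Math. Soc. 53 (2021).

\bibitem[Il]{Il} S. Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983).

\bibitem[IO]{IO} M. Izumi and K. Ohara, \emph{Toward the classification of strongly self-absorbing $\cstar$-dynamical systems of compact groups}, arXiv:2603.12966.

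\bibitem[JS]{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless $\cstar$-algebra}, Amer. J. Math. 121 (1999).

\bibitem[MN]{MN} R. Meyer and R. Nest, \emph{The Baum-Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem[Ne]{Ne} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[R]{R} M. R{\o}rdam, \emph{Classification of nuclear, simple $\cstar$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem[RW]{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang-Su algebra revisited}, J. Reine Angew. Math. 642 (2010).

\bibitem[Sch]{Sch} A. Schemaitat, \emph{The Jiang-Su algebra is strongly self-absorbing revisited}, arXiv:1910.08383.

\bibitem[Se]{Se} G. Segal, \emph{The representation ring of a compact Lie group}, Publ. Math. IH\'ES 34 (1968).

\bibitem[Sz1]{Sz1} G. Szab\'o, \emph{Strongly self-absorbing $\cstar$-dynamical systems}, Trans. Amer. Math. Soc. 370 (2018).

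\bibitem[Sz2]{Sz2} G. Szab\'o, \emph{Strongly self-absorbing $\cstar$-dynamical systems, II}, J. Noncommut. Geom. 12 (2018).

\bibitem[TW]{TW} A. Toms and W. Winter, \emph{Strongly self-absorbing $\cstar$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[V]{V} D. Voiculescu, \emph{A note on quasi-diagonal $\cstar$-algebras and homotopy}, Duke Math. J. 62 (1991).

\end{thebibliography}

\end{document}
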